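\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Sect}[2]{\section*{\normalsize\bf #1. #2}
\setcounter{section}{#1}\setcounter{theorem}{0}\setcounter{equation}{0}}
\newcommand{\Sub}[1]{\bigskip\noindent\textbf{#1.}}

\begin{document}

\title{Irreducible representations of elliptic $R$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\Sect{0}{Introduction}

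Fix an integer $n\ge2$, a complex elliptic curve $E$ and a point $\eta$ of $E$. To these data Belavin \cite{Be} attached a solution $R(u)$ of the Yang--Baxter equation, acting on $\CC^n\ot\CC^n$. For $n=2$ it is the $R$-matrix of Baxter's eight-vertex model \cite{Ba}. The relation
$$
R_{12}(u-v)\,T_1(u)\,T_2(v)=T_2(v)\,T_1(u)\,R_{12}(u-v)
$$
defines the \textit{elliptic $R$-algebra}. Its finite-dimensional modules are defined in Subsection 1.2. In the rational limit one gets the Yangian $\mathrm Y(\mathfrak{gl}_n)$, whose irreducible finite-dimensional modules Drinfeld \cite{D} classified by their highest weights. Belavin's matrix has a finite Heisenberg symmetry in place of the torus symmetry. So the modules carry no weight decomposition, and Drinfeld's method does not apply. In the present article we classify the irreducible finite-dimensional modules for every $n$ and every $\eta$ of infinite order, and construct each of them explicitly.

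The problem goes back to Sklyanin and Cherednik. Sklyanin \cite{S} took $n=2$ and matrices $T(u)$ whose entries are theta functions of the lowest order. For the resulting quadratic algebra he found analogues of the irreducible $\mathfrak{sl}_2$-modules. Smith and Staniszkis \cite{SS} classified the irreducible finite-dimensional modules of that algebra for $\eta$ of infinite order. Cherednik \cite{C1,C2} built modules for any $n$ by the fusion procedure; see also Hasegawa \cite{H}.

Highest weights do exist for the dynamical elliptic quantum groups, see \cite{FV,GT,Zh}. Etingof and Schiffmann \cite{ES} proved that, for Belavin's algebra and for the dynamical one, the categories generated by tensor products of vector representations are equivalent. This leaves the question whether the elliptic $R$-algebra has any further irreducible modules, apart from the obvious twists. We know of no earlier answer outside the case treated in \cite{SS}. We show that it has none.

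Our approach comes from the work of Khoroshkin, Nazarov and Papi \cite{KNP}. They obtained each irreducible finite-dimensional $\mathrm Y(\mathfrak{gl}_n)$-module, up to a scalar twist, as the image of an explicit operator reversing a tensor product of exterior powers of $\CC^n$. This made explicit the earlier realizations of \cite{AK,C2}. The operator is a product of $R$-matrices, and most of its apparent poles cancel on antisymmetric tensors. Neither the product nor the cancellation refers to weights, and both survive in the elliptic case. Theorem \ref{T1} is the resulting counterpart of their construction. Theorem \ref{T2} says that it gives every irreducible module exactly once.

In Section 2 orders of poles take over the role of highest vectors. Here we adapt arguments devised for quantum affine algebras by Kang, Kashiwara, Kim and Oh \cite{KKKO} and by Kashiwara, Kim, Oh and Park \cite{KKOP}. We also use the combinatorics of segments due to Zelevinsky \cite{Z}. The main new step is made in Section 3. We fuse an arbitrary irreducible module with a fundamental one at a point where the intertwining operator degenerates. Like a translation functor, this moves one zero of the quantum determinant by $\pm\eta$. Abel's theorem shows that some such move brings the zeroes closer together, so the process ends at a one-dimensional module.

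We do not treat points $\eta$ of finite order, and we do not compute the dimensions of the irreducible modules.

\Sect{1}{Representations of elliptic $R$-algebras}

\noindent\textbf{1.1.}
Let $\Ga=\ZZ+\ZZ\tau$ with $\operatorname{Im}\tau>0$, and put $E=\CC/\Ga$. Fix $\eta\in\CC$ whose image in $E$ has infinite order. Let $\theta$ be the odd Jacobi theta function and $\wp$ the Weierstrass function of $\Ga$. Put
$$
\phi(u,w)=\frac{\theta'(0)\,\theta(u+w)}{\theta(u)\,\theta(w)}\,.
$$
Let $V=\CC^n$ have the basis $e_j$ with $j\in\ZZ/n\ZZ$. Define operators on $V$ by $Ae_j=e^{2\pi\mathrm ij/n}e_j$ and $Be_j=e_{j-1}$. For $\om=\alpha+\beta\tau\in\Ga$ put $G_\om=A^\alpha B^\beta$. The operators $G_\om$ with $\om\in\Ga/n\Ga$ make a basis of $\End V$. The \textit{Belavin $R$-matrix} is
$$
R(u)=R(u,\eta)=\frac1n\sum_{\om\in\Ga/n\Ga}e^{2\pi\mathrm i\beta u/n}\,
\phi\Bigl(u,\frac{\eta+\om}n\Bigr)\,G_\om\ot G_\om^{-1}.
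$$
It commutes with every $G_\om\ot G_\om$. Its poles are simple and lie on $\Ga$. The residue at $u=0$ is the flip $P$ of the two tensor factors. We will use the following standard identities; see \cite{RT} and, for this form of $R(u)$, \cite{LOZ}:
\begin{gather}
\label{ybe}
R_{12}(u)\,R_{13}(u+v)\,R_{23}(v)=R_{23}(v)\,R_{13}(u+v)\,R_{12}(u),\\
\label{unit}R_{12}(u)\,R_{21}(-u)=\wp(\eta)-\wp(u),\\
\label{per}
R(u+\om)=e^{-2\pi\mathrm i\beta\eta/n}\,(G_\om^{-1}\ot1)\,R(u)\,(G_\om\ot1),\\
\label{sym}
R(u,\eta)\,P=R(\eta,u),\qquad P\,R(u,\eta)\,P=-R(-u,-\eta).
\end{gather}

Let $\La^k\subset V^{\ot k}$ be the space of antisymmetric tensors. By \eqref{sym} we have $R(\eta)P=R(\eta)$ and $PR(-\eta)=-R(-\eta)$. The function \eqref{unit} has a simple zero at $u=-\eta$, so the image of $R_{12}(-\eta)$ is the kernel of $R_{21}(\eta)$. Hence
\begin{equation}
\label{anti}
\im R(-\eta)=\La^2=\ker R(\eta).
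\end{equation}

\Sub{1.2}
A \textit{module} is a finite-dimensional vector space $W$ with a meromorphic function $T(u)=T_W(u)$ on $\CC$, valued in $\End(V\ot W)$. The function must be invertible for generic $u$ and satisfy
\begin{equation}
\label{rtt}
R_{12}(u-v)\,T_1(u)\,T_2(v)=T_2(v)\,T_1(u)\,R_{12}(u-v)
\end{equation}
on $V\ot V\ot W$. We impose no periodicity on it. We regard $T(u)$ as an $n\times n$ matrix with entries in $\End W$. Submodules and intertwining operators are defined by means of these entries. Two modules are \textit{similar} if they become isomorphic after $T(u)$ of one of them is multiplied by a non-zero scalar meromorphic function.

The tensor product $W\ot W'$ has the matrix $T_W(u)\,T_{W'}(u)$. We regard $W\ot W'$ and $W'\ot W$ as two module structures on the same vector space, and similarly for more factors.

For $\om\in\Ga/n\Ga$ the constant matrix $T(u)=G_\om$ defines a one-dimensional module $\CC_\om$. These $n^2$ modules are pairwise not similar. By \eqref{ybe}, for $z\in\CC$ the matrix $T(u)=R(u-z)$ makes $V$ into a module $\Phi_z$. By \eqref{per} the modules $\Phi_z$ and $\Phi_{z+\om}$ are similar.

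\Sub{1.3}
Choose a set $\mathcal Z\subset\CC$ of representatives for $E$ such that $\mathcal Z+\eta=\mathcal Z$. This is possible because $\eta$ has infinite order. For the same reason there is an additive map $h:\CC\to\mathbb Q$ with $h(\Ga)=0$ and $h(\eta)=1$. We fix one and call it the \textit{height}. Write $a<b$ if $b-a\in\{\eta,2\eta,\ldots\}$. The orbits of $\ZZ\eta$ on $\mathcal Z$ will be called \textit{lines}.

A \textit{segment} of length $k$, where $1\le k\le n$, is a subset
$$
\De=[a,b]=\{z_1,\ldots,z_k\}\subset\mathcal Z,\qquad z_i=a+(i-1)\eta,\quad b=z_k\,.
$$
By \eqref{ybe} and \eqref{anti} the subspace $\La^k$ is a submodule of $\Phi_{z_1}\ot\cdots\ot\Phi_{z_k}$. Denote it by $\Phi_\De$. If $k=n$, then the matrix $T(u)$ of this one-dimensional module commutes with all $G_\om$, and so is scalar. Tensoring with such a module is a similarity. If $k<n$, we call $\De$ \textit{proper} and $\Phi_\De$ \textit{fundamental}.

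For a second segment $\De'=\{z'_1,\ldots,z'_l\}$ consider the function of $x\in\CC$
\begin{equation}
\label{fused}
R_{\De\De'}(x)=\prod_{i=1,\ldots,k}^{\longleftarrow}\ \prod_{j=1,\ldots,l}^{\longrightarrow}R_{i,k+j}(z_i-z'_j+x).
\end{equation}
The index $i$ decreases from left to right, while $j$ increases. This product preserves $\La^k\ot\La^l$, see Subsection 2.1. We always restrict it to that subspace.

\Sub{1.4}
Take proper segments $\De_p=[a_p,b_p]$ of lengths $k_p$, where $p=1,\ldots,m$ and $m\ge0$. Call their sequence \textit{dominant} if there are no $p<q$ with $b_q<b_p$. This is the analogue of the dominance condition in \cite[Subsection 2.8]{KNP}. Every finite multiset of proper segments has a dominant ordering.

For $p<q$ let $R_{\De_q\De_p}(x)$ act in the $q$th and $p$th factors of $\La^{k_1}\ot\cdots\ot\La^{k_m}$. Let $r_{pq}$ be its residue at $x=0$ if $b_p=b_q$ and $k_p\le k_q$. In all other cases let $r_{pq}$ be its value at $x=0$. Put
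\begin{equation}
\label{I}
I=(r_{12})\,(r_{13}\,r_{23})\cdots(r_{1m}\cdots r_{m-1,m}).
\end{equation}

\begin{theorem}
\label{T1}
For a dominant sequence all the $r_{pq}$ are defined, and $I$ is a non-zero intertwining operator
\begin{equation}
\label{stand}
\Phi_{\De_1}\ot\cdots\ot\Phi_{\De_m}\ \to\ \Phi_{\De_m}\ot\cdots\ot\Phi_{\De_1}\,.
\end{equation}
Its kernel contains every proper submodule. Hence its image $L(\De_1,\ldots,\De_m)$ is irreducible. Up to isomorphism, the image does not depend on the dominant ordering of the segments.
\end{theorem}

\begin{theorem}
\label{T2}
Every irreducible module is similar to $\CC_\om\ot L(\De_1,\ldots,\De_m)$ for a unique $\om\in\Ga/n\Ga$ and a unique multiset of proper segments $\De_1,\ldots,\De_m$.
\end{theorem}

The points $b_p$ with $k_p=k$ form an effective divisor on $E$. So the similarity classes of irreducible modules are parametrized by an element of $(\ZZ/n\ZZ)^2$ and $n-1$ arbitrary effective divisors on $E$. These divisors replace the Drinfeld polynomials.

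Theorem \ref{T1} is proved in Subsection 2.6. The uniqueness in Theorem \ref{T2} is proved in Subsection 2.8, and the existence in Section 3.

\Sect{2}{Intertwining operators}

\noindent\textbf{2.1.}
Let $W$ be a module and $\De=\{z_1,\ldots,z_k\}$ a segment. Put $v=u+\eta$ in \eqref{rtt}. By \eqref{anti} the product $T_2(u+\eta)\,T_1(u)$ preserves $\La^2\ot W$. Hence
$$
T_k(z_k+x)\cdots T_1(z_1+x)
$$
preserves $\La^k\ot W$. Denote its restriction by $T^\De_W(x)$. This is a generically invertible matrix whose entries preserve all submodules of $W$. For $W=\Phi_{\De'}$ it equals $R_{\De\De'}(x)$. Moreover,
\begin{equation}
\label{mult}
T^\De_{W\ot W'}(x)=T^\De_W(x)\,T^\De_{W'}(x).
\end{equation}
By \eqref{rtt} the operator $T^\De_W(x)$ intertwines $W\ot\Phi_{\De+x}$ with $\Phi_{\De+x}\ot W$, where $\Phi_{\De+x}$ is $\Phi_\De$ with all $z_i$ shifted by $x$.

For a generically invertible meromorphic matrix function $F(x)$ let $\ord F$ be the lowest power of $x$ in its Laurent expansion at $0$. Let $r$ and $\bar r$ be the coefficients of the lowest powers in $F$ and in $F^{-1}$. Put
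$$
d(F)=-\ord F-\ord F^{-1}.
$$
This is the difference between the largest and the smallest exponent in the Smith normal form of $F$ at $0$. So $d(F)=0$ exactly when $r$ is invertible. If $d(F)>0$, then $\bar r$ is not invertible either. If $d(F)=1$, then $\ker r=\im\bar r$.

For $F=T^\De_W$ we write $d(\De,W)$, $r(\De,W)$ and $\bar r(\De,W)$. The last two are non-zero intertwining operators
$$
r(\De,W):\ W\ot\Phi_\De\to\Phi_\De\ot W,\qquad
\bar r(\De,W):\ \Phi_\De\ot W\to W\ot\Phi_\De\,.
$$
If $d(\De,W)=d(\De,W')=0$, then by \eqref{mult} the same holds for every non-zero subquotient of $W\ot W'$. Note also that $d(\De,\CC_\om)=0$.

The next lemma is the cancellation of poles from \cite[Subsections 2.1 and 2.2]{KNP}, carried over to our $R$-matrix.

\begin{lemma}
\label{cancel}
Let $\De=[a,b]$. The poles of $T_{\Phi_\De}(u)$ lie in $a+\Ga$, and those of $T^\De_{\Phi_z}(x)$ lie in $z-b+\Ga$. All these poles are simple.
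\end{lemma}

\begin{proof}
Give the label $0$ to the copy of $V$ outside $\La^k$. The first function is $R_{01}(u-z_1)\cdots R_{0k}(u-z_k)$. Its residue at $u=z_{i+1}$ contains the adjacent factors
$$
R_{0i}(\eta)\,P_{0,i+1}=P_{0,i+1}\,R_{i+1,i}(\eta).
$$
The factors to their right do not involve the labels $i,i+1$. So the residue vanishes on $V\ot\La^k$ by \eqref{anti}. The residue of the second function at $x=z-z_i$ with $i<k$ contains $R_{i+1,0}(\eta)\,P_{i0}=P_{i0}\,R_{i+1,i}(\eta)$, and vanishes for the same reason. Now use \eqref{per}.
\end{proof}

\Sub{2.2}
The \textit{quantum determinant} $q_W(u)\in\End W$ is the restriction of
$$
T_n(u)\,T_{n-1}(u-\eta)\cdots T_1(u-(n-1)\eta)
$$
to $\La^n\ot W$. It is generically invertible and multiplicative under tensor products. It commutes with the entries of $T(v)$, since a segment of length $n$ gives a scalar module. So it is scalar when $W$ is irreducible.

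The module $\Phi_z$ is irreducible, because the entries of $P$ span $\End V$. By \eqref{per} its quantum determinant has period $1$ and is multiplied by $e^{-2\pi\mathrm i\eta}$ under $u\mapsto u+\tau$. By Lemma \ref{cancel} it has at most simple poles, on $z+\Ga$. Hence it is a non-zero multiple of $\theta(u-z+\eta)/\theta(u-z)$. Therefore
\begin{equation}
\label{qdet}
q_{\Phi_{[a,b]}}(u)=\mathrm{const}\cdot\frac{\theta(u-a+\eta)}{\theta(u-b)}\,.
\end{equation}

For a proper segment $\De=[a,b]$ of length $k$ put
$$
\De^+=[\,b+\eta,\ a+(n-1)\eta\,].
$$
The map $\De\mapsto\De^+$ is a bijection on the set of proper segments, and $\De^{++}=\De+n\eta$. The line $\La^n\subset\La^k\ot\La^{n-k}$ is spanned by a non-degenerate tensor. Use it to choose dual bases of $\La^k$ and $\La^{n-k}$. In these bases the definition of the quantum determinant reads
\begin{equation}
\label{cross}
T^{\De^+}_W(x)\ T^\De_W(x)^{\,t}=q_W(a+(n-1)\eta+x).
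\end{equation}
Here $t$ transposes a matrix with entries in $\End W$ and leaves each entry unchanged.

\Sub{2.3}
Say that $\De=[a,b]$ \textit{precedes} $\De'=[a',b']$ if $a<a'\le b+\eta$ and $b<b'$.

\begin{lemma}
\label{pairs}
We have $d(\De,\Phi_{\De'})=d(\De',\Phi_\De)\le1$. This number is zero unless one of the segments precedes the other and their union has at most $n$ points. If $b=b'$, then $\ord R_{\De\De'}$ equals $-1$ for $a\le a'$ and $0$ for $a>a'$.
\end{lemma}

\begin{proof}
By \eqref{unit}, with the two tensor factors matched in the obvious way,
\begin{equation}
\label{funit}
R_{\De\De'}(x)\,R_{\De'\De}(-x)=\prod_{z\in\De,\ z'\in\De'}\bigl(\wp(\eta)-\wp(z-z'+x)\bigr).
\end{equation}
This gives the symmetry of $d$. The order of the right hand side at $x=0$ is
$$
e=\delta_{a',b+\eta}+\delta_{a,b'+\eta}-\delta_{aa'}-\delta_{bb'}\,.
$$
Put $\varepsilon=1$ if $a\le a'\le b\le b'$, and $\varepsilon=0$ otherwise. Define $\varepsilon'$ by exchanging the segments. Apply Lemma \ref{cancel} to \eqref{fused}, grouping the factors first by $i$ and then by $j$. The pole at $0$ is at most simple, and it can occur only if $a'\in\De$ and $b\in\De'$. So $\ord R_{\De\De'}\ge-\varepsilon$, and
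$$
d(\De,\Phi_{\De'})=e-\ord R_{\De\De'}-\ord R_{\De'\De}\le e+\varepsilon+\varepsilon'.
$$
The right hand side is $1$ if one segment precedes the other. It is $0$ if the segments are nested, or disjoint and not adjacent. In these cases equality holds throughout, which gives the assertion for $b=b'$.

It remains to bound the union. If one of the segments has length $n$, then $R_{\De\De'}$ is scalar and $d=0$. Let both be proper. Write $\doteq$ for equality up to a scalar function. By \eqref{cross}, the inverse of $R_{\De^+\De'^+}(x)$ is $\doteq$ to $R_{\De\De'^+}(x)$ transposed in the factor of $\De$. By \eqref{funit} and \eqref{cross},
$$
R_{\De\De'^+}(x)\doteq R_{\De'^+\De}(-x)^{-1}\doteq R_{\De'\De}(-x)^{\,t},
$$
where $t$ acts in the factor of $\De'$. Transposition in both factors preserves $d$. Hence $d(\De^+,\Phi_{\De'^+})=d(\De,\Phi_{\De'})$. Suppose this number is $1$ and $\De$ precedes $\De'$. Then $\De^+$ must precede $\De'^+$. So $b'+\eta\le a+n\eta$, that is $|\De\cup\De'|\le n$.
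\end{proof}

\Sub{2.4}
Let $\sigma$ be the flip of the two factors of $\La^k\ot\La^k$.

\begin{proposition}
\label{flip}
The operators $r(\De,\Phi_\De)$ and $\bar r(\De,\Phi_\De)$ are non-zero multiples of $\sigma$. In particular, the module $\Phi_\De$ is irreducible.
\end{proposition}

\begin{proof}
By Lemma \ref{pairs} the function $R_{\De\De}(x)$ has a simple pole at $0$. Write its residue as $\sigma K$. By \eqref{funit} the square $K^2=c$ is a non-zero scalar.

Keep $\tau$ and $k$ fixed and vary $\eta$. Both $K$ and $c$ are meromorphic in $\eta$. For every $\eta$ of infinite order, $(\operatorname{tr}K)^2/c$ is the square of an integer. A meromorphic function taking some value at uncountably many points is constant. So this ratio is constant.

When $\eta\to0$, the function $\eta R(\eta x)$ tends to $1+P/x$, uniformly on compact sets avoiding $x=0$. Hence $\eta^{k^2}R_{\De\De}(\eta x)$ tends to the product of Yang $R$-matrices considered in \cite{KNP} for $m=2$ and $\nu_1=\nu_2=k$. By the additive formula of \cite[Subsection 2.5]{KNP}, on $\La^k\ot\La^k$ that product equals
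$$
1+\sum_{s=1}^k\frac{\Pi_s}{(x+k-1)\cdots(x+k-s)}\,.
$$
Here $\Pi_s$ is the sum of all products of $s$ disjoint transpositions, each exchanging one of the first $k$ tensor factors with one of the last $k$. On $\La^k\ot\La^k$ we have $\Pi_k=k!\,\sigma$. So the residue at $x=0$ is $k\sigma$, and $\eta^{k^2-1}K$ tends to the scalar $k$.

The constant ratio is therefore the square of $\dim(\La^k\ot\La^k)$. The operator $K$ is diagonalizable with eigenvalues $\pm\sqrt c$, so it is scalar. The last assertion holds since the entries of $\sigma$ span $\End\La^k$.
\end{proof}

\Sub{2.5}
The arguments of this subsection follow \cite{KKKO}.

\begin{lemma}
\label{comp}
Let $S$ be a submodule of $W\ot W'$. The largest subspace $N\subset W$ with $N\ot W'\subset S$ is a submodule. So is the smallest subspace $N'\subset W'$ with $S\subset W\ot N'$. Both assertions remain true for a submodule of $W'\ot W$.
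\end{lemma}

\begin{proof}
Let $u$ be generic. The operator $T_{W'}(u)$ maps $V\ot N\ot W'$ onto itself. Hence $T_W(u)$ maps this space into $V\ot S$, and so preserves $V\ot N$. Next,
$$
T_{W'}(u)(V\ot S)=T_W(u)^{-1}(V\ot S)\subset V\ot W\ot N'.
$$
Applying linear forms on $W$ shows that $T_{W'}(u)$ preserves $V\ot N'$. For $W'\ot W$ use $T(u)^{-1}$ in place of $T(u)$; it preserves the same subspaces.
\end{proof}

\begin{proposition}
\label{head}
Let $X=\Phi_\De$, and let $L$ be an irreducible module.

{\rm(i)} Let $\pi:W\to L$ be a surjection whose kernel contains every proper submodule of $W$. Then $(1\ot\pi)\,r(\De,W)$ vanishes on every proper submodule of $W\ot X$. In particular, $L\ot X$ is irreducible if $d(\De,L)=0$.

{\rm(ii)} Every non-zero submodule of $X\ot L$ contains the image of $r(\De,L)$. Every non-zero submodule of $L\ot X$ contains the image of $\bar r(\De,L)$.
\end{proposition}

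\begin{proof}
Give the label $0$ to the auxiliary copy of $\La^k$, and the label $1$ to $X$.

(i) Put $r=r(\De,W)$, and let $S\subset W\ot X$ be a proper submodule. By \eqref{mult} and Proposition \ref{flip}, the operator $r_{0W}\,\sigma_{01}$ preserves $\La^k\ot S$. It sends $v\ot s$ to $r(s)\ot v$, where $r(s)$ occupies the places $0,W$. Hence $r(S)\subset\La^k\ot N$, where $N=\{w\in W:\ w\ot X\subset S\}$. By Lemma \ref{comp} this is a proper submodule of $W$, so $\pi(N)=0$.

(ii) Put $r=r(\De,L)$, and let $S\subset X\ot L$ be a non-zero submodule. Now $\sigma_{01}\,r_{0L}=r_{1L}\,\sigma_{01}$ preserves $\La^k\ot S$. Applying linear forms at the place $0$ shows that $S$ contains $r(v\ot l)$ for all $v\in\La^k$ and all $L$-components $l$ of the vectors of $S$. By Lemma \ref{comp} these components span $L$. The second assertion is proved in the same way, using the inverse of \eqref{mult}.
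\end{proof}

\Sub{2.6}
We now prove Theorem \ref{T1}. Put $X_p=\Phi_{\De_p}$. For $p<q$ dominance leaves three cases.

(a) The two segments lie on different lines. Then $R_{\De_q\De_p}(x)$ is holomorphic and invertible at $0$. By \eqref{qdet} and \eqref{cross} so is its transpose in the factor of $\De_q$.

(b) We have $b_p<b_q$. Every point of $\De_q^+$ exceeds every point of $\De_p$ by at least $2\eta$. So $R_{\De_q^+\De_p}(x)$ is holomorphic and invertible at $0$. By \eqref{qdet} the right hand side of \eqref{cross} is finite and non-zero there. Hence $R_{\De_q\De_p}(x)$ is holomorphic at $0$, and the transpose of its value is invertible.

(c) We have $b_p=b_q$. By Lemma \ref{pairs} the operator $r_{pq}$ is the leading coefficient of $R_{\De_q\De_p}(x)$, and is invertible.

Thus $r_{pq}=r(\De_q,X_p)$ in all cases, and $I$ is an intertwining operator \eqref{stand}. We use induction on $m$. For $j<m$ the module $X_1\ot\cdots\ot X_j$ has a unique maximal submodule. Let $L_j$ be the quotient by it, with $L_0$ trivial. There is a surjection $\pi_j:L_{j-1}\ot X_j\to L_j$.

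Put $s_j=r_{1m}\cdots r_{jm}$ and $s_0=1$. This is the coefficient of the lowest possible power of $x$ in the matrix $T^{\De_m}(x)$ of $X_1\ot\cdots\ot X_j$. So its entries preserve all submodules. We claim that $s_j$ induces a non-zero operator on $\La^{k_m}\ot L_j$.

Suppose first that none of the pairs $(1,m),\ldots,(j,m)$ is of type (c). The entries of different factors of $s_j$ commute, so $s_j^{\,t}=r_{jm}^{\,t}\cdots r_{1m}^{\,t}$ is invertible. It stays invertible on every subquotient, and the claim follows.

Otherwise, by dominance, the pair $(j,m)$ is of type (a) or (c). So $r_{jm}$ is invertible. If the claim failed for $j$, then $(1\ot\pi_j)\,s_{j-1}$ would vanish on $\La^{k_m}\ot L_{j-1}\ot X_j$. The entries of $s_{j-1}$ would then map $L_{j-1}$ into $\{l:\ l\ot X_j\subset\ker\pi_j\}$. This subspace is zero by Lemma \ref{comp}. So the claim would fail for $j-1$. The claim follows by induction on $j$.

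Let $I'$ be the operator \eqref{I} for the first $m-1$ segments, so that $I=I's_{m-1}$. The claim for $j=m-1$ shows that $I\ne0$ and that $s_{m-1}=r(\De_m,X_1\ot\cdots\ot X_{m-1})$. By Proposition \ref{head}(i) the operator $I$ vanishes on every proper submodule.

Finally, any two dominant orderings are joined by exchanges of adjacent segments of types (a) and (c). These exchanges are isomorphisms of the tensor products. Theorem \ref{T1} is proved.

\Sub{2.7}
Here we show how to put a tensor product into dominant order. For the empty set let $\Phi_\varnothing$ be the trivial module.

\begin{lemma}
\label{linked}
Suppose that $\De$ precedes $\De'$ and $|\De\cup\De'|\le n$. Then the image of $r(\De,\Phi_{\De'})$ is isomorphic to $\Phi_{\De\cup\De'}\ot\Phi_{\De\cap\De'}$.
\end{lemma}

\begin{proof}
The last module is irreducible by Lemma \ref{pairs} and Proposition \ref{head}(i). By Proposition \ref{head}(ii) it suffices to map it non-trivially to $\Phi_\De\ot\Phi_{\De'}$. If the segments are disjoint, use the inclusion. Otherwise put $\Theta=\De'\setminus\De$. The disjoint case gives a surjection $\Phi_\Theta\ot\Phi_{\De\cap\De'}\to\Phi_{\De'}$. Consider the composition
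$$
\Phi_{\De\cup\De'}\ot\Phi_{\De\cap\De'}\ \subset\ \Phi_\De\ot\Phi_\Theta\ot\Phi_{\De\cap\De'}\ \to\ \Phi_\De\ot\Phi_{\De'}\,.
$$
It is non-zero, since the $\Phi_\Theta$-components of the vectors of $\Phi_{\De\cup\De'}$ span $\Phi_\Theta$.
\end{proof}

\begin{corollary}
\label{adj}
Let $L,L'$ be irreducible modules and $\De$ a proper segment. The following assertions hold up to similarity.

{\rm(i)} $L'$ is a submodule of $L\ot\Phi_{\De^+}$ if and only if $L$ is a quotient of $L'\ot\Phi_\De$.

{\rm(ii)} If $L'$ is a submodule of $\Phi_\De\ot L$, then $L$ is a quotient of $\Phi_{\De^+}\ot L'$.
\end{corollary}

\begin{proof}
The scalar module $\Phi_{\De\cup\De^+}$ is a submodule of $\Phi_\De\ot\Phi_{\De^+}$, spanned by a non-degenerate tensor. By Lemma \ref{linked} it is also a quotient of $\Phi_{\De^+}\ot\Phi_\De$. The resulting pairing is non-degenerate by Lemma \ref{comp}, as both factors are irreducible. Composing with this tensor or this pairing turns each of the given non-zero maps into the required one.
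\end{proof}

\begin{proposition}
\label{straight}
Every irreducible quotient $L$ of a tensor product of fundamental modules is similar to some $L(\De_1,\ldots,\De_m)$.
\end{proposition}

\begin{proof}
Consider the products $\Phi_{\De_1}\ot\cdots\ot\Phi_{\De_m}$ having $L$ as a quotient, with a fixed sum of lengths $k_p$. Segments of length $n$ are allowed here. Among them take those with the largest $\sum k_p^2$. Among the latter take one with the fewest \textit{inversions}, that is pairs $p<q$ with $h(b_p)>h(b_q)$. Let $\pi$ be its surjection onto $L$.

Suppose there is an inversion. Then there is one between adjacent factors, say $\Phi_{\De'}\ot\Phi_\De$. Put $r=r(\De,\Phi_{\De'})$ and $\bar r=\bar r(\De,\Phi_{\De'})$. The composition $\pi\bar r$ vanishes, since otherwise we could exchange the two factors and remove an inversion. So $\bar r$ is not invertible. By Lemma \ref{pairs} we get $d(\De,\Phi_{\De'})=1$, the segment $\De$ precedes $\De'$, and $|\De\cup\De'|\le n$.

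Now $\im\bar r=\ker r$, so $\pi$ factors through $r$. By Lemma \ref{linked} we can replace the two factors by $\Phi_{\De\cup\De'}\ot\Phi_{\De\cap\De'}$. This increases $\sum k_p^2$, a contradiction.

Thus there are no inversions. Omit the scalar factors and apply Theorem \ref{T1}.
\end{proof}

\Sub{2.8}
Let us prove the uniqueness in Theorem \ref{T2}. Put $L=\CC_\om\ot L(\De_1,\ldots,\De_m)$. The numbers $d(\Theta,L)$ depend only on the similarity class of $L$. If a line contains none of the $\De_p$, then $d(\Theta,L)=0$ for all segments $\Theta$ on it.

Take a line containing some $\De_p$. Among the $\De_p$ on it consider those with the greatest upper end $b$, and let $\De=[a,b]$ be a shortest of them. We may assume that $\De=\De_m$. Put $L'=\CC_\om\ot L(\De_1,\ldots,\De_{m-1})$. By Corollary \ref{adj} and Proposition \ref{head}(ii), the module $L'$ is similar to the only irreducible submodule of $L\ot\Phi_{\De^+}$.

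Let $\Theta$ be a segment on this line. Suppose its lower end exceeds $b+\eta$, or equals $b+\eta$ while $\Theta$ is longer than $\De^+$. Then $d(\Theta,\Phi_{\De_p})=0$ for all $p$ by Lemma \ref{pairs}. So $d(\Theta,L)=d(\Theta,L')=0$. This applies in particular to $\Theta=\De^{++}$.

We claim that $d(\De^+,L)>0$. Otherwise $L\ot\Phi_{\De^+}$ is irreducible, and hence similar to $L'$. Then \eqref{mult} gives $d(\De^{++},\Phi_{\De^+})=0$. So $\Phi_{\De^+}\ot\Phi_{\De^{++}}$ is irreducible. But it contains a one-dimensional submodule, a contradiction.

Thus among the segments $\Theta$ on our line with $d(\Theta,L)>0$, the segment $\De^+$ has the greatest lower end, and is the longest with that end. So the similarity class of $L$ determines $\De$, and then the similarity class of $L'$. By induction on $m$ it determines all the segments, and finally $\om$.

\Sect{3}{Completeness}

\noindent\textbf{3.1.}
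From now on $L$ is an arbitrary irreducible module, with the matrix $T(u)$. We first show that it is automatically quasi-periodic.

\begin{lemma}
\label{auto}
For every $\om\in\Ga$ there is a scalar function $f_\om(u)$ such that
\begin{equation}
\label{quasi}
T(u+\om)=f_\om(u)\,G_\om^{-1}\,T(u)\,G_\om\,.
\end{equation}
\end{lemma}

\begin{proof}
Put $S(u)=G_\om T(u+\om)\,G_\om^{-1}$. By \eqref{per} and \eqref{rtt},
$$
R_{12}(u-v)\,S_1(u)\,T_2(v)=T_2(v)\,S_1(u)\,R_{12}(u-v).
$$
The residue at $v=u$ gives $S_2(u)\,T_1(u)=T_2(u)\,S_1(u)$. Hence
$$
T_2(u)^{-1}S_2(u)=S_1(u)\,T_1(u)^{-1}.
$$
Both sides therefore act trivially on the two copies of $V$. So $S(u)=C(u)\,T(u)$ with $C(u)\in\End L$. Substitute this in the first relation and compare with \eqref{rtt}. We find that $C(u)$ commutes with all entries of $T(v)$. By Schur's lemma it is scalar.
\end{proof}

Call $L$ \textit{holomorphic} if $T(u)$ is entire and every $f_\om(u)$ is entire without zeroes. The functions $f_\om$ then define a line bundle $\mathcal F$ on $E$. The quantum determinant $q_L$ is a non-zero holomorphic section of a product of $n$ translates of $\mathcal F$. Let $y_1,\ldots,y_N$ be its zeroes on $E$, listed with multiplicities. Then $N=N(L)=n\deg\mathcal F$. Define the \textit{spread}
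$$
s(L)=\sum_{i<j}\bigl(h(y_i)-h(y_j)\bigr)^2\ge0.
$$

Call $L$ \textit{reduced} if $T(u)$ is entire and is non-zero at every point. A reduced module is holomorphic. By the Weierstrass theorem every irreducible module is similar to a reduced one. If a holomorphic module is not reduced, then dividing $T(u)$ by theta functions gives a reduced module with a smaller $N$.

\begin{lemma}
\label{zero}
A holomorphic irreducible module with $N(L)=0$ is similar to some $\CC_\om$.
\end{lemma}

\begin{proof}
Write $T(u)=\sum G_\om\ot C_\om(u)$, the sum being over $\Ga/n\Ga$. Conjugation by the operators $G_{\om'}$ multiplies the $G_\om$ by pairwise distinct unitary characters of $\Ga$. So the matrix elements of the functions $C_\om(u)$ are holomorphic sections of $n^2$ pairwise non-isomorphic line bundles of degree zero. At most one of these bundles is trivial, and the others have no non-zero sections. Hence $T(u)=f(u)\,G_\om\ot C$ for a single $\om$, a scalar function $f$ and a constant operator $C$. Since $L$ is irreducible, it is one-dimensional.
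\end{proof}

\Sub{3.2}
The next proposition supplies the points at which we will fuse. It rests on comparing the determinant of an operator with that of its partial transpose.

\begin{proposition}
\label{abel}
Let $L$ be reduced and $N(L)>0$. There are $y,w\in\mathcal Z$ such that
$$
d(\{y\},L)>0,\qquad d(\{w\}^+,L)>0,\qquad h(y)-h(w)\ge n.
$$
\end{proposition}

\begin{proof}
Let $\Sigma$ and $\Sigma'$ be the sets of points of $E$ satisfying the first and the second inequality respectively. The set $\Sigma$ is not empty, since $T(u)$ cannot be invertible everywhere when $q_L$ has a zero.

Restrict the product $T_{n-1}(u+(n-1)\eta)\cdots T_1(u+\eta)$ to $\La^{n-1}\ot L$. Multiply it by a scalar function so that it becomes entire and non-zero at every point. Denote the result by $U(u)$. Then $\det U(u)$ vanishes exactly on $\Sigma'$. By \eqref{cross} for the segments of length $n-1$, the matrix $U(u)^t$ is a scalar function times $T(u+n\eta)^{-1}$. This matrix too is entire and non-zero at every point. So $\det U(u)^t$ vanishes exactly on $\Sigma-n\eta$. Both determinants here are the ordinary ones, taken on the space $\La^{n-1}\ot L$.

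By \eqref{quasi}, a shift of $u$ by $\om\in\Ga$ conjugates $U(u)$ by a constant operator on $\La^{n-1}$ and multiplies it by an entire scalar function without zeroes. The same holds for $U(u)^t$, with the same scalar function. So the ratio of the two determinants is an elliptic function.

Hence the two determinants have the same positive number of zeroes on $E$. By Abel's theorem the sums of these zeroes in $E$ are equal. So the two collections of zeroes have the same mean height. Therefore the least height on $\Sigma'$ does not exceed the greatest height on $\Sigma-n\eta$.
\end{proof}

\Sub{3.3}
Each of these two points gives a way to move one zero of $q_L$.

\begin{proposition}
\label{moves}
Let $L$ be a reduced irreducible module.

{\rm(i)} Suppose that $d(\{y\},L)>0$. Then there is a holomorphic irreducible module $L'$ similar to a submodule of $L\ot\Phi_y$, such that the zeroes of $q_{L'}$ are those of $q_L$ with one point $y$ replaced by $y-\eta$.

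{\rm(ii)} Suppose that $d(\{w\}^+,L)>0$. Then there is a holomorphic irreducible module $L'$ similar to a submodule of $\Phi_{\{w\}^+}\ot L$, such that the zeroes of $q_{L'}$ are those of $q_L$ with one point $w+(n-1)\eta$ replaced by $w+n\eta$.
\end{proposition}

\begin{proof}
(i) Since $L$ is reduced, $r(\{y\},L)=T(y)$. Its kernel is a non-zero submodule of $L\ot\Phi_y$. Let $L'$ be an irreducible submodule of this kernel. The matrix of $L\ot\Phi_y$ is $T_{0L}(u)\,R_{01}(u-y)$, where $0$ labels the auxiliary space and $1$ labels $\Phi_y$. Its residue at $u=y$ is
$$
T_{0L}(y)\,P_{01}=P_{01}\,T_{1L}(y),
$$
which vanishes on $V\ot L'$. By \eqref{per} and \eqref{quasi} the module $L'$ is holomorphic. By \eqref{qdet},
$$
q_{L'}(u)=\mathrm{const}\cdot q_L(u)\,\frac{\theta(u-y+\eta)}{\theta(u-y)}\,.
$$

(ii) Put $\De=\{w\}^+=[w+\eta,\,w+(n-1)\eta]$ and $X=\Phi_\De$. The kernel of $\bar r=\bar r(\De,L)$ is a non-zero submodule of $X\ot L$. Let $M$ be an irreducible submodule of this kernel. By \eqref{mult} and Proposition \ref{flip}, the leading coefficient of $T^\De_{X\ot L}(x)^{-1}$ is a multiple of $\bar r_{0L}\,\sigma_{01}=\sigma_{01}\,\bar r_{1L}$. It vanishes on $\La^{n-1}\ot M$. Hence
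$$
\ord\,(T^\De_M)^{-1}>\ord\,(T^\De_X)^{-1}+\ord\,(T^\De_L)^{-1}.
$$
For each of the three modules $W=M,X,L$, the relation \eqref{cross} reads
$$
T_W(w+x)^t=T^\De_W(x)^{-1}\,q_W(w+(n-1)\eta+x).
$$
Since $q_M=q_X\,q_L$, the same strict inequality holds for the orders of $T_M(u)$, $T_X(u)$ and $T_L(u)$ at $u=w$.

By Lemma \ref{cancel} the matrix $T_X(u)$ has at most simple poles, on $w+\eta+\Ga$. So the same is true of $T_M(u)$, and the inequality gives $T_M(w)=0$. Define $L'$ by multiplying $T_M(u)$ by $\theta(u-w-\eta)/\theta(u-w)$. Then $L'$ is holomorphic. This multiplier contributes the factor $\theta(u-w-n\eta)/\theta(u-w)$ to the quantum determinant. Together with \eqref{qdet} for $X$, it gives
$$
q_{L'}(u)=\mathrm{const}\cdot q_L(u)\,\frac{\theta(u-w-n\eta)}{\theta(u-w-(n-1)\eta)}\,.
$$
In both cases $q_{L'}$ is entire, so the removed point was indeed a zero of $q_L$.
\end{proof}

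\Sub{3.4}
We can now reach every irreducible module.

\begin{proposition}
\label{quot}
Every irreducible module is similar to a quotient of $\CC_\om\ot X_1\ot\cdots\ot X_m$ for some $\om$ and some fundamental modules $X_1,\ldots,X_m$.
\end{proposition}

\begin{proof}
We may assume that the module $L$ is holomorphic. Use induction on $N=N(L)$ and, for a fixed $N$, on the integer part of $s(L)$. The case $N=0$ is Lemma \ref{zero}. If $L$ is not reduced, it is similar to a module with a smaller $N$. So let $L$ be reduced and $N>0$.

Take $y,w$ from Proposition \ref{abel}. Let $L_1$ and $L_2$ be the modules given by parts (i) and (ii) of Proposition \ref{moves}. Both have the same $N$ as $L$. Put $H=h(y_1)+\cdots+h(y_N)$, so that $s(L)=N\sum h(y_i)^2-H^2$. Then
\begin{align*}
s(L_1)-s(L)&=N\bigl(1-2h(y)\bigr)+2H-1,\\
s(L_2)-s(L)&=N\bigl(2h(w)+2n-1\bigr)-2H-1.
\end{align*}
The sum of the two differences is $2N\bigl(n-h(y)+h(w)\bigr)-2\le-2$. So for one of the two modules, call it $L'$, we have $s(L')\le s(L)-1$. The induction assumption applies to $L'$.

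By Corollary \ref{adj} the module $L$ is similar to a quotient of $L'\ot X$ or of $X\ot L'$, with $X$ fundamental. Since $X\ot\CC_\om$ is isomorphic to $\CC_\om\ot X$, the induction step is complete.
\end{proof}

Let $L$ be irreducible, and take $\om$ from Proposition \ref{quot}. Then $\CC_{-\om}\ot L$ is similar to an irreducible quotient of a tensor product of fundamental modules. By Proposition \ref{straight} it is similar to some $L(\De_1,\ldots,\De_m)$. Together with Subsection 2.8, this proves Theorem \ref{T2}.

\renewcommand\refname{\normalsize\bf References}
\end{document}
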